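\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Hm}{\mathcal H^m}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{The Yang--Mills flow in higher dimensions: energy identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the energy identity for the Yang--Mills flow on closed manifolds of any dimension $n\ge5$, at finite and at infinite time. The density of the defect measure is almost everywhere a finite sum of energies of Yang--Mills connections on $S^4$. The identity also holds for every sequence of smooth connections with $F_A$ and $d_A^*F_A$ bounded in $L^2$, and this exponent for $d_A^*F_A$ is sharp. In addition, we obtain an a priori space-time $L^1$ bound for the Hessian of the curvature along the flow.
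\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq5$, and put $m=n-4$. Let $G$ be a compact Lie group with a fixed invariant inner product on its Lie algebra. The Yang--Mills energy of a connection $A$ on a principal $G$-bundle over $M$ is
\[
E(A)=\int_M|F_A|^2\,dV,\qquad |F_A|^2=\sum_{i<j}|F_{ij}|^2 .
\]
We call $\tau_A=d_A^*F_A$ the tension of $A$. Yang--Mills connections are the solutions of $\tau_A=0$, and the Yang--Mills flow is
\begin{equation}\label{flow}
\partial_tA=-d_A^*F_A .
\end{equation}

The energy is scale invariant in dimension four, where it can concentrate at points and produce Yang--Mills connections on $S^4$; see Uhlenbeck \cite{U1,U2}. In higher dimensions, Nakajima \cite{Na} and Tian \cite{Ti} showed that Yang--Mills connections of bounded energy concentrate on a set of dimension $m$, and Tian proved that this set is rectifiable. The energy identity asserts that the density of the lost energy is the sum of the energies of the bubbles. Rivi\`ere \cite{Ri} proved it assuming an $L^1$ bound on $\nabla_A^2F_A$. Naber and Valtorta \cite{NV1} then proved both this bound and the identity for stationary Yang--Mills connections. For harmonic maps, the identity is due to Lin--Rivi\`ere \cite{LR} for spheres and to Naber--Valtorta \cite{NV2} in general. The Hessian bound for general targets was obtained recently in \cite{H1,H2}, and Lin--Wang \cite{LW} treated heat flows into spheres.

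Less is known for \eqref{flow}. In dimension four, the energy identity can be found in Hong--Schabrun \cite{HS}, and Waldron \cite{W1} proved that there are no finite time singularities. For $n\ge5$ such singularities do occur \cite{Nai}. The concentration set was studied by Hong--Tian \cite{HT}, Kelleher--Streets \cite{KS} and Waldron \cite{W2}, whose results include its rectifiability and the existence of blow-up limits. To our knowledge, it has remained open whether the bubbles account for all of the lost energy. We show that they do.

We first say what a bubble is. Let $\Sigma\subset M$ have an approximate tangent $m$-plane at $x$, and use normal coordinates $(z,y)\in T_x\Sigma\times(T_x\Sigma)^\perp=\R^m\times\R^4$. Put $\pi(z,y)=y$. A non-flat Yang--Mills connection $b$ over $S^4=\R^4\cup\{\infty\}$ is a \emph{bubble} of a sequence $A_k$ at $x$, with centres $p_k\to0$ and scales $\lambda_k\to0$, if the following holds for some finite set $Z\subset\R^4$. In suitable local gauges on $\R^m\times(\R^4\setminus Z)$, the pull-backs of $A_k$ by $\xi\mapsto p_k+\lambda_k\xi$ converge to $\pi^*b$ in $L^2_\loc$, and their curvatures converge weakly in $L^2_\loc$. Bubbles $b^1,\dots,b^J$ are \emph{distinct} if, for each $k$, their centres have the same $z$-coordinate, and
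\begin{equation}\label{orth}
\frac{\lambda_k^i}{\lambda_k^j}+\frac{\lambda_k^j}{\lambda_k^i}+\frac{|p_k^i-p_k^j|}{\lambda_k^i+\lambda_k^j}\to\infty\qquad\text{for }i\ne j .
\end{equation}

The first theorem concerns the inhomogeneous Yang--Mills equation. It assumes no Morrey bound on the curvature, and the bundle may depend on $k$.

\begin{theorem}\label{thm1}
Let $A_k$ be smooth $G$-connections over $M$ with
\[
\|F_{A_k}\|_{L^2(M)}+\|d_{A_k}^*F_{A_k}\|_{L^2(M)}\le\Lambda .
\]
After passing to a subsequence, there are $f\in L^2(M)$, an $m$-rectifiable set $\Sigma$ with $\Hm(\Sigma)<\infty$, and a positive function $\theta$ on $\Sigma$ such that

{\upshape(i)} $|F_{A_k}|\to f$ in $L^p(M)$ for all $1\le p<2$;

{\upshape(ii)} $|F_{A_k}|^2dV\rightharpoonup f^2dV+\theta\,\Hm|_\Sigma$ as measures;

{\upshape(iii)} for $\Hm$-a.e.\ $x\in\Sigma$, a further subsequence has finitely many distinct bubbles $b^1,\dots,b^J$ at $x$, and
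\[
\theta(x)=\sum_{j=1}^J\int_{S^4}|F_{b^j}|^2 .
\]
\end{theorem}

The theorem fails if the tension is only controlled in $L^p$ with $p<2$; see Remark \ref{sharp}. Along the flow, no bound on the tension at the given time is needed.

\begin{theorem}\label{thm2}
Let $A_k$ be smooth solutions of \eqref{flow} on $M\times[0,T]$, $0<T<\infty$, with $E(A_k(0))\le\Lambda$ and
\begin{equation}\label{nojump}
\lim_{s\downarrow0}\limsup_{k\to\infty}\big(E(A_k(T-s))-E(A_k(T))\big)=0 .
\end{equation}
Then the conclusions of Theorem \ref{thm1} hold for $A_k(T)$, where the bubbles in {\upshape(iii)} are those of a sequence $A_{k_i}(t_i)$ with $t_i\to T$.
\end{theorem}

\begin{corollary}\label{cor}
The energy identity, in the form of Theorem \ref{thm2}, holds

{\upshape(a)} for $A(t_k)$, whenever $A$ is a smooth solution of \eqref{flow} on $[0,T_*)$, $T_*\le\infty$, and $t_k\to T_*$;

{\upshape(b)} for $A_k(t)$ at all but countably many times $t$, whenever $A_k$ are smooth solutions on a common interval with uniformly bounded energy.
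\end{corollary}

The same method gives the parabolic version of the Hessian estimate of \cite{NV1}.

\begin{theorem}\label{thm3}
Let $A$ be a smooth solution of \eqref{flow} on $[0,T_*)$ with $E(A(0))\le\Lambda$, and let $t_0>0$. If $t_0\le t_1<t_2<T_*$ and $t_2-t_1\le1$, then
\[
\int_{t_1}^{t_2}\!\!\int_M|\nabla_A^2F_A|\,dV\,dt\le C(M,G,\Lambda,t_0).
\]
In particular, $\nabla_A^2F_A$ is integrable up to a finite singular time.
\end{theorem}

We work with smooth connections throughout, whereas \cite{NV1} allows singular stationary ones. We do not decide whether $\Hm(\Sigma)$ can be positive in Corollary \ref{cor}(a) when $T_*<\infty$.

Our starting point is the work of Guo, Qi, Sun and Wang \cite{GQSW} on the inhomogeneous Lamm--Rivi\`ere system in dimension four. They split off the inhomogeneous term by a linear problem, bound the angular derivatives in $L^{2,1}$ and $L^{4,2}$, prove smallness in the weak Lorentz spaces on necks, and conclude by duality. This use of duality goes back to \cite{LR,Ri} and to Laurain--Rivi\`ere \cite{LaR}. We carry the scheme over to connections in three steps.
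\begin{itemize}
\item We split off the tension by a spectral cut-off of $d_A+d_A^*$. The high part of the curvature is small in $L^2$. The low part is bounded by $v^2$, with $v$ controlled in $W^{1,2}$. This is the main new estimate. It rests on a refined Kato inequality, a tool that goes back to Stein--Weiss \cite{SW} and that R\aa de \cite{Ra} applied to $|F_A|^{1/2}$ in dimension four.
\item On a four-dimensional slice, $v^2$ is bounded in $L^{2,1}$. What remains of the curvature after the bubbles are removed is small in $L^{2,\infty}$. By duality, it carries no energy.
\item In dimension $n$, the Fefferman--Phong inequality takes the place of this duality. It excludes diffuse defect measures and yields the Hessian bound.
\end{itemize}

Section \ref{s2} collects the function space inequalities and the known results on connections that we use. Section \ref{s3} contains the main estimate. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}.

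\section{Preliminaries and auxiliary results}\label{s2}

\subsection{Function spaces}

Let $\dot W^{1,2}(\R^4)=\{w\in L^4:\nabla w\in L^2\}$. H\"older's and Sobolev's inequalities in Lorentz spaces \cite{ON} give
\begin{equation}\label{dual}
\int_{\R^4}|q|\,w^2\le C\|q\|_{L^{2,\infty}}\|w^2\|_{L^{2,1}},\qquad
\|w^2\|_{L^{2,1}}\le C\|w\|_{L^{4,2}}^2\le C\|\nabla w\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{neck}
Let $q_k$ be bounded in $L^2(\R^4)$, and suppose that
\begin{equation}\label{vanish}
\delta_k:=\sup_{y\in\R^4,\ \lambda>0}\lambda^{-2}\int_{B_\lambda(y)}|q_k|\to0 .
\end{equation}
Suppose also that for each $\eta>0$ we have $|q_k|\le w_k^2+h_k$, where $w_k\ge0$ is bounded in $\dot W^{1,2}$ and $\|h_k\|_{L^2}\le\eta$. Then $q_k\to0$ in $L^2$.
\end{lemma}

\begin{proof}
Fix $\eta,s>0$ and put $Y=\{|q_k|>2s,\ h_k\le s\}$. On $Y$ we have $w_k>\sqrt s$. Tile $\R^4$ by cubes $Q$ of side $s^{-1/2}$. By \eqref{vanish}, each cube satisfies $s^2|Y\cap Q|\le\delta_k$.

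The mean of $w_k$ exceeds $\sqrt s/2$ on at most $16\|w_k\|_{L^4}^4$ cubes. On every other cube, the Sobolev--Poincar\'e inequality gives $s^2|Y\cap Q|\le C(\int_Q|\nabla w_k|^2)^2$, and hence $s^2|Y\cap Q|\le C\delta_k^{1/2}\int_Q|\nabla w_k|^2$. Summing over the cubes,
\[
s^2|\{|q_k|>2s\}|\le\eta^2+16\delta_k\|w_k\|_{L^4}^4+C\delta_k^{1/2}\|\nabla w_k\|_{L^2}^2 .
\]
Take the supremum over $s$, let $k\to\infty$, and then let $\eta\to0$. This shows that $\|q_k\|_{L^{2,\infty}}\to0$. Now \eqref{dual} gives, for each $\eta$,
\[
\|q_k\|_{L^2}^2\le C\|q_k\|_{L^{2,\infty}}\|\nabla w_k\|_{L^2}^2+\eta\|q_k\|_{L^2}.
\]
Thus $\limsup_k\|q_k\|_{L^2}\le\eta$.
\end{proof}

On $M$, the role of $L^{2,\infty}$ is played by the Morrey norm
\[
\|q\|_*=\sup_{x\in M,\ 0<r\le\operatorname{diam}M}r^2\Big(r^{-n}\int_{B_r(x)}|q|^{3/2}\Big)^{2/3}.
\]
The Fefferman--Phong inequality \cite{Fe,CF}, transferred to $M$ by a partition of unity, states that
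\begin{equation}\label{FP}
\int_M|q|\,v^2\le C(M)\|q\|_*\|v\|_{W^{1,2}(M)}^2 .
\end{equation}

For a measure $\mu$ on $M$, put $\mu^{x,r}(Y)=r^{-m}\mu(\exp_x(rY))$ for $Y\subset T_xM$. We use Preiss's theorem in the following form. It follows from the Euclidean one by embedding $M$ isometrically and differentiating measures.

\begin{theorem}[\cite{Pr}]\label{preiss}
Let $\mu$ be a finite measure on $M$ and $\Sigma_0$ a Borel set. Suppose that $\lim_{r\to0}r^{-m}\mu(B_r(x))$ exists in $(0,\infty)$ for $\mu$-a.e.\ $x\in\Sigma_0$. Then $\mu|_{\Sigma_0}=\theta\Hm|_\Sigma$ with $\Sigma\subset\Sigma_0$ rectifiable and $\theta>0$. Moreover, for $\Hm$-a.e.\ $x\in\Sigma$ we have $\mu^{x,r}\rightharpoonup\theta(x)\Hm|_{T_x\Sigma}$ as $r\to0$.
\end{theorem}

\subsection{Regularity and compactness results for connections}

The first statement combines Uhlenbeck's gauge fixing, regularity and removable singularity theorems \cite{U1,U2}, Sedlacek's patching argument \cite{Se}, and the energy gap on $S^4$.

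\begin{theorem}[Compactness in dimension four]\label{four}
Let $a_k$ be smooth connections of uniformly bounded energy, defined on balls that exhaust $\R^4$. Along a subsequence, there are a finite set $Z$ and a countable cover of $\R^4\setminus Z$ by balls $B$ such that, in smooth Coulomb gauges on each $B$, $a_k$ converges weakly in $W^{1,2}(B)$.

If all the limits are weak solutions of the Yang--Mills equation, then they are local expressions of a smooth Yang--Mills connection $b$ over $S^4$. In particular, $|F_b(y)|\le C_b(1+|y|^2)^{-2}$. Either $b$ is flat, or its energy is at least a constant $\varepsilon_G>0$.
\end{theorem}

In an orthonormal frame, the stress-energy tensor of a connection is
\[
S_{ij}=|F|^2\delta_{ij}-2\sum_l\langle F_{il},F_{jl}\rangle .
\]
From the definition and the Bianchi identity,
\begin{equation}\label{stress}
\operatorname{tr}S=m|F|^2,\qquad S\le|F|^2g,\qquad|\divv S|\le2|F||\tau| .
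\end{equation}
Put $\mu=|F|^2dV$ and $\kappa=(|F|^2+|F||\tau|)dV$. Let $d=d(x,\cdot)$ and $X=d\,\nabla d$, so that $\nabla X=g+O(d^2)$. The divergence theorem for $S(X,\cdot)$ on $B_s(x)$ gives
\begin{equation}\label{mono}
\frac{d}{ds}\big(s^{-m}\mu(B_s(x))\big)\ge-C(M)s^{-m}\kappa(B_s(x))
\end{equation}
for $s$ less than half the injectivity radius.

Along \eqref{flow} we have $\partial_tF=-d_A\tau$. Hence $\frac d{dt}E=-2\|\tau\|_{L^2}^2$, and for $\varphi\in C^1(M)$,
\begin{equation}\label{local}
\Big|\frac d{dt}\int_M\varphi|F|^2\Big|\le2\int_M\big(|\varphi||\tau|^2+|\nabla\varphi||F||\tau|\big).
\end{equation}
Write $P_r(x,t)=B_r(x)\times[t-r^2,t]$ and
\[
\Phi(x,t;r)=r^{-m}\int_Me^{-d(x,\cdot)^2/4r^2}|F(t-r^2)|^2\,dV .
\]

\begin{theorem}[Monotonicity and $\varepsilon$-regularity]\label{reg}
Let $A$ be a smooth solution of \eqref{flow} with $E(A(0))\le\Lambda$, and let $t_0>0$. There are $r_0,\varepsilon_0,\delta\in(0,1)$ and $C$, depending only on $M,G,\Lambda,t_0$, with $r_0^2\le t_0/2$, such that the following hold for $t\ge t_0$ and $0<s\le r\le r_0$.
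\begin{enumerate}
\item $\Phi(x,t;s)\le\Phi(x,t;r)+Cr$.
\item $\int_{B_R(x)}|F(t')|^2\le CR^m$ for all $R>0$ and $t'\ge t_0/2$.
\item If $\Phi(x,t;r)\le\varepsilon_0$, then $|F|\le(\delta r)^{-2}$ on $P_{\delta r}(x,t)$.
\item If $|F|\le r^{-2}$ on $P_r(x,t)$, then
\[
r|\nabla_AF|(x,t)+r^2|\nabla_A^2F|(x,t)\le Cr^{-n-2}\iint_{P_{r/2}(x,t)}|F| .
\]
\end{enumerate}
\end{theorem}

Parts (1)--(3) come from the monotonicity formula and the small action theorem of Hamilton \cite{Ha} and Chen--Shen \cite{CS}; see also \cite{HT,W2}. The bound (2) is what makes $\delta$ independent of $r$. Part (4) is the mean value inequality for $(\partial_t-\Delta)|F|\le Cr^{-2}|F|$, followed by the usual interior derivative estimates. We note that (2) implies the tail bound
\begin{equation}\label{tail}
r^{-m}\int_{M\setminus B_{Nr}(x)}e^{-d(x,\cdot)^2/4r^2}|F(t')|^2\le Ce^{-N^2/8}\qquad(t'\ge t_0/2).
\end{equation}

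\section{Estimate of the square root of the curvature}\label{s3}

In this section $A$ is any smooth connection over a closed manifold with $|\mathrm{Rm}|\le\Gamma$. Consider $\D=d_A+d_A^*$, acting on forms of all degrees with values in the adjoint bundle. This operator is self-adjoint and elliptic. In an orthonormal frame,
\begin{equation}\label{dirac}
\D=\sum_ic_i\nabla_i,\qquad\D^2=\nabla_A^*\nabla_A+\mathcal R,\qquad|\mathcal R|\le C(n,G)(|F_A|+\Gamma),
\end{equation}
where each $c_i=e^i\wedge\cdot-\iota_{e_i}$ is an isometry. The Bianchi identity gives $\D F_A=\tau_A$. Let $\Pi_K$ be the spectral projection of $\D$ onto $[-K,K]$.

\begin{theorem}\label{key}
Let $K\ge1$ and $\psi=\Pi_K\psi$. Then $\psi=v\sigma$, where $v\geq0$ is a smooth function and $\sigma$ is a smooth form, with
\[
|\sigma|\le v,\qquad\|v^2\|_{L^2}\le2\|\psi\|_{L^2}.
\]
Moreover, for every Lipschitz function $\chi$,
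\begin{equation}\label{keyest}
\int\chi^2\big(|\nabla v|^2+|\nabla_A\sigma|^2\big)\le C(n,G,\Gamma)\int\big(\chi^2(K^2+|F_A|)+|\nabla\chi|^2\big)v^2 .
\end{equation}
\end{theorem}

\begin{proof}
We may assume $\psi\ne0$. We first turn the spectral bound into a pointwise one. Put
\[
\Psi=(\psi_j)_{j\ge0},\qquad\psi_j=(2K)^{-j}\D^j\psi .
\]
Operators act on $\Psi$ componentwise, and pointwise norms are taken in $\ell^2$. We have $\|\psi_j\|_{L^2}\le2^{-j}\|\psi\|_{L^2}$, so $\|\Psi\|_{L^2}^2\le\frac43\|\psi\|_{L^2}^2$. The range of $\Pi_K$ is a finite-dimensional space of smooth forms, so all series below converge smoothly. Since $\D\psi_j=2K\psi_{j+1}$, at every point
\begin{equation}\label{pointwise}
|\psi|\le|\Psi|,\qquad|\D\Psi|\le2K|\Psi|,\qquad|\D^2\Psi|\le4K^2|\Psi| .
\end{equation}
Let $u=(|\Psi|^2+\epsilon^2)^{1/2}$, with $\epsilon>0$ so small that $\|u\|_{L^2}\le2\|\psi\|_{L^2}$.

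At a given point, choose the frame so that $\nabla u$ is a multiple of $e_1$. Then $|\nabla u|\le|\nabla_1\Psi|$. By \eqref{dirac},
\[
|\nabla_1\Psi|^2\le\Big(|\D\Psi|+\sum_{i\ge2}|\nabla_i\Psi|\Big)^2\le n\Big(|\D\Psi|^2+\sum_{i\ge2}|\nabla_i\Psi|^2\Big).
\]
Adding $n|\nabla_1\Psi|^2$ to both sides gives the refined Kato inequality
\[
|\nabla u|^2\le\frac n{n+1}\big(|\nabla_A\Psi|^2+|\D\Psi|^2\big).
\]
With \eqref{dirac} and \eqref{pointwise}, it follows that
\begin{align*}
u\Delta u&=|\nabla_A\Psi|^2-|\nabla u|^2-\langle\D^2\Psi-\mathcal R\Psi,\Psi\rangle\\
&\ge\frac1{n+1}|\nabla_A\Psi|^2-C(K^2+|F_A|)u^2 .
\end{align*}
Multiply by $\chi^2/u$ and integrate. The left-hand side becomes
\[
-2\int\chi\nabla\chi\cdot\nabla u\le\frac1{2(n+1)}\int\chi^2\frac{|\nabla_A\Psi|^2}u+C\int|\nabla\chi|^2u .
\]
Therefore
\[
\int\chi^2\frac{|\nabla_A\Psi|^2}u\le C\int\big(\chi^2(K^2+|F_A|)+|\nabla\chi|^2\big)u .
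\]
Set $v=u^{1/2}$ and $\sigma=\psi/v$. Then $|\sigma|\le v$ and $|\nabla v|+|\nabla_A\sigma|\le2|\nabla_A\Psi|/v$, which proves \eqref{keyest}.
\end{proof}

\begin{corollary}\label{split}
Let $0\le\chi\le1$ be smooth, with support $\Omega$, and suppose that
\[
\|\nabla\chi\|_{L^\infty}+\Vol(\Omega)+\|F_A\|_{L^2(\Omega)}+\|\tau_A\|_{L^2(\Omega)}\le\Lambda' .
\]
For every $K\ge1$ there is a smooth decomposition $\chi F_A=v\sigma+h$ with $|\sigma|\le v$ and
\[
\|h\|_{L^2}\le\frac CK,\qquad\int\chi^2\big(v^2+|\nabla v|^2+|\nabla_A\sigma|^2\big)\le CK^2,
\]
where $C=C(n,G,\Gamma,\Lambda')$.
\end{corollary}

\begin{proof}
We have $|\D(\chi F_A)|\le\chi|\tau_A|+|\nabla\chi||F_A|$. So $h=(1-\Pi_K)(\chi F_A)$ has norm at most $C/K$. Apply Theorem \ref{key} to $\Pi_K(\chi F_A)$, and use the Cauchy--Schwarz inequality on $\Omega$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s4}

We first treat concentration on a plane. We write $F_k$ and $\tau_k$ for the curvature and tension of $A_k$. Replacing $g$ by $r^{-2}g$ multiplies $|F|^2dV$ by $r^{-m}$ and $|\tau|^2dV$ by $r^{2-m}$.

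\begin{proposition}\label{flat}
Let $x\in M$ and $r_k\to0$, and use normal coordinates $(z,y)\in\R^m\times\R^4$ at $x$ for the metric $g_k=r_k^{-2}g$. Let $A_k$ be smooth connections such that, with respect to $g_k$,
\[
|F_k|^2dV\rightharpoonup\theta\,\Hm|_{\{y=0\}},\qquad\tau_k\to0\ \text{ in }L^2_\loc(\R^n),
\]
where $\theta>0$ is a constant. Then a subsequence has finitely many distinct bubbles whose energies add up to $\theta$.
\end{proposition}

\begin{proof}
The metrics $g_k$ have uniformly bounded curvature and converge smoothly to the Euclidean metric on compact sets. We use Euclidean norms in the coordinates. Let $F_k^\parallel$ consist of the components of $F_k$ with at least one $z$-index. Fix $\zeta\in C_c^\infty(B_1^4)$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$.

\smallskip
\noindent\textbf{Step 1: The energy of a slice.}
This step follows the usual blow-up analysis; compare \cite{Ti,LW}. Let $S^k$ be the Euclidean stress-energy tensor of $A_k$. By \eqref{stress},
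\begin{equation}\label{divS}
\sum_i\partial_i(S^k_{ij}+X^k_{ij})=Y^k_j,\qquad X^k,Y^k\to0\ \text{ in }L^1_\loc .
\end{equation}
Every weak limit of $S^k$ is thus a divergence-free measure supported on $\{y=0\}$. Testing it with $\varphi\sum_j y^j\partial_{y^j}$, where $\varphi\in C_c^\infty(\R^n)$, shows that its trace over the $y$-directions vanishes. For $S^k$ this trace is $4|F_{zz}|^2+2|F_{zy}|^2$. Hence $F_k^\parallel\to0$ in $L^2_\loc$, and
\[
\beta_k:=|F_k^\parallel|^2+|\tau_k|^2+|y|^2|F_k|^2\to0\quad\text{in }L^1_\loc .
\]

Put $e_k(z)=\int\zeta(y)^2|F_k|^2(z,y)\,dy$, so that $e_k\to\theta$ in distributions. Take the $z$-components of \eqref{divS}, multiply by $\zeta^2$, and integrate in $y$. Since $S^k_{zz}=|F_k|^2I+O(|F_k^\parallel|^2)$ and $S^k_{zy}=O(|F_k||F_k^\parallel|)$, we get
\[
\nabla e_k=\divv X'_k+Y'_k,\qquad X_k',Y_k'\to0\ \text{ in }L^1_\loc(\R^m).
\]
It follows that $e_k\to\theta$ in measure on $B_1^m$. This is Allard's strong constancy argument \cite{Al2}, which we recall. Cut off $X_k'$ and $Y_k'$ outside $B_2^m$, and put $e_k'=\Delta^{-1}\divv(\divv X_k'+Y_k')$. Then $e_k'\to0$ in distributions and, by the weak $(1,1)$ estimate, locally in measure. The difference $e_k-e_k'$ is harmonic in $B_2^m$, so it tends to $\theta$ uniformly on $B_1^m$.

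\smallskip
\noindent\textbf{Step 2: Choice of a slice.}
Apply Corollary \ref{split} on $(M,g_k)$ with $K=2^N$, $N\in\mathbb N$, and with a fixed coordinate cut-off equal to $1$ on $B_2^m\times B_2^4$. On that set we obtain $F_k=v_k^N\sigma_k^N+h_k^N$. The function
\[
\sum_N\Big(2^N|h_k^N|^2+8^{-N}\big(|v_k^N|^2+|\nabla v_k^N|^2+|\nabla_{A_k}\sigma_k^N|^2\big)\Big)
\]
has bounded integral there. By Step 1, Chebyshev's inequality and the Hardy--Littlewood maximal inequality in $z$, we can choose $z_k\in B_1^m$ such that $e_k(z_k)\to\theta$,
\begin{equation}\label{max}
\sup_{0<s\le1}s^{-m}\!\int_{B_s^m(z_k)\times B_2^4}\!\beta_k\to0,\qquad
\sup_{0<s\le1}s^{-m}\!\int_{B_s^m(z_k)\times B_2^4}\!|F_k|^2\le C,
\end{equation}
and such that on the slice $\{z_k\}\times B_2^4$, for all $N$,
\begin{equation}\label{slice}
\|h_k^N\|_{L^2}^2\le C2^{-N},\qquad\|v_k^N\|_{W^{1,2}}^2+\|\nabla_{A_k}\sigma_k^N\|_{L^2}^2\le C8^N .
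\end{equation}
Letting $s\to0$ in \eqref{max}, we see that the energy on the slice is bounded and that $\beta_k(z_k,\cdot)\to0$ in $L^1(B_2^4)$. Thus the functions $f_k=\zeta|F_k|(z_k,\cdot)$ on $\R^4$ satisfy
\begin{equation}\label{fk}
\|f_k\|_{L^2}^2\to\theta,\qquad\big\||y|f_k\big\|_{L^2}\to0,\qquad\|f_k\|_{L^1}\to0 .
\end{equation}
The third limit follows from the first two.

\smallskip
\noindent\textbf{Step 3: Blow-up on the slice.}
Given $y_k\in\R^4$ and $\lambda_k>0$, define unitary operators on $L^2(\R^4)$ by $T_k\phi=\lambda_k^2\phi(y_k+\lambda_k\,\cdot)$. We claim that a subsequence of $T_kf_k$ converges in $L^1_\loc(\R^4)$. We also claim that the limit is either zero or $|F_b|$, for a bubble $b$ with centres $(z_k,y_k)$ and scales $\lambda_k$ in the present coordinates.

By \eqref{fk}, a subsequence tends to zero unless $\lambda_k\to0$ and $y_k\to0$. So assume both. Let $\tilde A_k$ be the pull-back of $A_k$ by $(z,y)\mapsto(z_k+\lambda_kz,y_k+\lambda_ky)$, and let $a_k$ be its restriction to $\{z=0\}$. Apply Theorem \ref{four}, and fix a ball $B$ of the cover, so that $a_k\rightharpoonup b$ in $W^{1,2}(B)$.

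Extend the gauge from $\{0\}\times B$ to $B_R^m\times B$ by parallel transport along the rays $s\mapsto(sz,y)$. If $W=\sum z^a\partial_{z^a}$, then $\iota_W\tilde A_k=0$ in this gauge, and so $\mathcal L_W\tilde A_k=\iota_W\tilde F_k$. Integration along the rays gives
\[
|\tilde A_k-\pi^*a_k|(z,y)\le|z|\int_0^1|\tilde F_k^\parallel|(sz,y)\,ds .
\]
The quantities in \eqref{max} that involve $F_k$ and $F_k^\parallel$ are scale invariant. By Minkowski's inequality,
\[
\|\tilde A_k-\pi^*a_k\|_{L^2(B_R^m\times B)}\le R\int_0^1\Big(s^{-m}\int_{B_{sR}^m\times B}|\tilde F_k^\parallel|^2\Big)^{1/2}ds\to0 .
\]
So $\tilde A_k\to\pi^*b$ in $L^2(B_R^m\times B)$. Again by \eqref{max}, $\tilde F_k$ is bounded in $L^2$ and the rescaled tension $\tilde\tau_k$ tends to zero in $L^2$. In particular, $\tilde F_k\rightharpoonup\pi^*F_b$. For a test form $\phi$ we may therefore pass to the limit in
\[
\int\langle\tilde F_k,d\phi+[\tilde A_k\wedge\phi]\rangle=\int\langle\tilde\tau_k,\phi\rangle,
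\]
where the integrals use the rescaled metrics. Thus $\pi^*b$, and hence $b$, is weakly Yang--Mills. By Theorem \ref{four}, the local limits define a smooth Yang--Mills connection $b$ over $S^4$.

It remains to prove strong convergence on the slice. Fix $N$ and regard the components of forms as Lie algebra valued functions. Let $\hat v_k,\hat\sigma_k,\hat h_k$ be $\lambda_kv_k^N$, $\lambda_k\sigma_k^N$, $\lambda_k^2h_k^N$, evaluated at $(z_k,y_k+\lambda_ky)$. Then
\[
\tilde F_k(0,\cdot)=\hat v_k\hat\sigma_k+\hat h_k,\qquad\|\hat h_k\|_{L^2(B)}^2\le C2^{-N}.
\]
By \eqref{slice} and Sobolev's inequality, $\hat v_k$ and $\hat\sigma_k$ are bounded in $L^4(B)$, and $\nabla\hat v_k$ and $\nabla_{a_k}\hat\sigma_k$ are bounded in $L^2(B)$. As $a_k$ is bounded in $L^4(B)$, both $\hat v_k$ and $\hat\sigma_k$ are bounded in $W^{1,2}(B)$. So their product is precompact in $L^1(B)$.

Since $N$ is arbitrary, $\tilde F_k(0,\cdot)$ is precompact in $L^1(B)$. Its part $\tilde F_k^\parallel(0,\cdot)$ tends to zero, and the rest is $F_{a_k}\rightharpoonup F_b$. Hence $T_kf_k\to|F_b|$ in $L^1_\loc(\R^4\setminus Z)$. The $L^2$ bound extends the convergence across $Z$, and the claim follows.

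\smallskip
\noindent\textbf{Step 4: Extraction of the bubbles.}
Call two sequences $T_k,T_k'$ orthogonal if their parameters satisfy \eqref{orth}. In that case $T_k(T_k')^{-1}\phi\to0$ in $L^1_\loc$ and weakly in $L^2$, for every $\phi\in L^2$.

Suppose we have found pairwise orthogonal $T_k^1,\dots,T_k^J$ and bubbles $b^j$ with $T_k^jf_k\to|F_{b^j}|$ in $L^1_\loc$. We start with $J=0$. Put
\[
q_k=f_k-\sum_{j=1}^J(T_k^j)^{-1}|F_{b^j}| .
\]
Then $T_k^jq_k\to0$ in $L^1_\loc$ for each $j$. Expanding the square gives
\begin{equation}\label{bessel}
\theta=\sum_{j=1}^J\|F_{b^j}\|_{L^2}^2+\lim_k\|q_k\|_{L^2}^2 .
\end{equation}

If \eqref{vanish} fails, then along a subsequence there are $T_k$ with $\int_{B_1}|T_kq_k|\ge c>0$. Because $T_k^jq_k\to0$ in $L^1_\loc$, the sequence $T_k$ is orthogonal to every $T_k^j$. Hence $T_kf_k-T_kq_k\to0$ in $L^1_\loc$, and Step 3 produces a further bubble. By \eqref{bessel}, this can happen at most $\theta/\varepsilon_G$ times. We may thus assume that \eqref{vanish} holds.

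\smallskip
\noindent\textbf{Step 5: Duality.}
Take $0\le\zeta'\in C_c^\infty(B_2^4)$ equal to $1$ on $B_1^4$. Fix $N$ and set
\[
w_k(y)=\zeta'(y)v_k^N(z_k,y)+\sum_{j=1}^J\frac{C_{b^j}^{1/2}\,\lambda_k^j}{(\lambda_k^j)^2+|y-y_k^j|^2}.
\]
By \eqref{slice}, $w_k$ is bounded in $\dot W^{1,2}(\R^4)$. The decay of $F_{b^j}$ gives
\[
|q_k|\le w_k^2+\zeta|h_k^N(z_k,\cdot)| .
\]
Since $N$ is arbitrary, Lemma \ref{neck} shows that $q_k\to0$ in $L^2$. Now \eqref{bessel} is the required identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
\textbf{Step 1: The defect measure.}
Corollary \ref{split} with $\chi=1$ gives, for each $K\geq1$,
\begin{equation}\label{global}
F_k=v_k\sigma_k+h_k,\qquad\|h_k\|_{L^2}\le C/K,\qquad\|v_k\|_{W^{1,2}}+\big\||\sigma_k|\big\|_{W^{1,2}}\le CK .
\end{equation}
Thus $|F_k|$ lies within $C/K$ in $L^2$ of a bounded subset of $W^{1,1}(M)$. It is therefore precompact in $L^1$, and (i) follows by interpolation.

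Pass to a subsequence along which
\[
\mu_k=|F_k|^2dV\rightharpoonup\mu,\quad\kappa_k=(|F_k|^2+|F_k||\tau_k|)dV\rightharpoonup\kappa,\quad|\tau_k|^2dV\rightharpoonup\omega .
\]
By Fatou's lemma, $\nu=\mu-f^2dV\ge0$. For every $L>0$ we have $\min(|F_k|,L)^2\to\min(f,L)^2$ in $L^1$. Hence, for open $U$,
\begin{equation}\label{high}
\nu(U)\le\liminf_k\mu_k\big(U\cap\{|F_k|>L\}\big).
\end{equation}

By differentiation of measures, for $\mu$-a.e.\ $x$ there is $C_x$ such that
\begin{equation}\label{diff}
(\kappa+\omega)(B_s(x))\le C_x\,\mu(B_s(x))\quad\text{for all small }s .
\end{equation}
Inequality \eqref{mono} passes to the limit as an inequality between distributions in $s$. At such $x$, the function $e^{CC_xs}s^{-m}\mu(B_s(x))$ is therefore nondecreasing for small $s$. So
\[
\Theta(x)=\lim_{s\to0}s^{-m}\mu(B_s(x))
\]
exists and is finite $\mu$-almost everywhere.

\smallskip
\noindent\textbf{Step 2: There is no diffuse part.}
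We show that $\nu(\{\Theta=0\})=0$. By Egorov's theorem, it suffices to prove $\nu(Y)=0$ for a compact set $Y$ on which $s^{-m}\mu(B_s(x))\to0$ uniformly.

Given a small $\epsilon>0$, choose $r\le\epsilon$ such that $\mu(B_{3r}(x))<\epsilon^2r^m$ on $Y$. Let $U\supset Y$ be a finite union of balls of radius $r$ centred on $Y$. For large $k$, we have $\mu_k(B_r(x))\le\epsilon^2r^m$ for all $x\in U$. As in Allard's compactness theorem \cite{Al1}, consider
\[
U_k=\{x\in U:\ \kappa_k(B_s(x))\le r^{-1}\mu_k(B_s(x))\text{ for all }s\le r\}.
\]
Besicovitch's covering theorem gives $\mu_k(U\setminus U_k)\le Cr\kappa_k(M)\le C\epsilon$. By \eqref{mono},
\[
\mu_k(B_s(x))\le C\epsilon^2s^m\qquad\text{for }x\in U_k,\ s\le r .
\]

Let $q_k=|F_k|\mathbf 1_{U_k\cap\{|F_k|>L\}}$. By H\"older's inequality, balls of radius at most $r/2$ contribute at most $C\epsilon$ to $\|q_k\|_*$. Since $\int_Mq_k^{3/2}\le L^{-1/2}\Lambda^2$, so do the larger balls once $L=L(r,\epsilon)$ is large. Now \eqref{FP} and \eqref{global} give
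\[
\int_Mq_k^2=\int_Mq_k|F_k|\le\int_Mq_kv_k^2+\int_Mq_k|h_k|\le CK^2\epsilon+C/K .
\]
By \eqref{high}, $\nu(Y)\le C\epsilon+CK^2\epsilon+C/K$. Let $\epsilon\to0$ and then $K\to\infty$ to get $\nu(Y)=0$.

\smallskip
\noindent\textbf{Step 3: Quantization.}
The set $\Sigma_0=\{0<\Theta<\infty\}$ has zero volume, so $\nu=\mu|_{\Sigma_0}$ by Step 2. Theorem \ref{preiss} gives (ii).

Fix $x\in\Sigma$ at which \eqref{diff} holds and $\mu^{x,r}\rightharpoonup\theta(x)\Hm|_{T_x\Sigma}$. For each $R$ we have $r^{2-m}\omega(B_{Rr}(x))=O(r^2)$. A diagonal choice of $r_i\to0$ and $k_i\to\infty$ therefore satisfies the hypotheses of Proposition \ref{flat}. This proves (iii). Finally, $\theta\ge\varepsilon_G$ almost everywhere on $\Sigma$, so $\Hm(\Sigma)\le\Lambda^2/\varepsilon_G$.
\end{proof}

\begin{remark}\label{sharp}
Let $M$ be a flat torus, $G=SU(2)$ and $1\le p<2$. Near a small round $m$-sphere of radius $\ell$, the metric is $(\ell+y^1)^2g_{S^m}+|dy|^2$ with $y\in\R^4$. If $A$ is the pull-back of a connection $a$ in the $y$-variables, then $|\tau_A|\le|\tau_a|+m(\ell+y^1)^{-1}|F_a|$.

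Take for $a$ the standard instanton of scale $\lambda$, cut off in its singular gauge on a fixed small annulus, and extend $A$ trivially. As $\lambda\to0$, both $F_A$ and $\tau_A$ tend to zero in $L^p$, while $|F_A|^2dV$ tends to a fixed multiple of $\Hm$ on the sphere. Every finite measure is a weak limit of sums of such measures over disjoint spheres. By a diagonal argument, every finite measure is the defect measure of a sequence with bounded energy and $\|\tau_k\|_{L^p}\to0$.
\end{remark}

\section{Proof of Theorem \ref{thm2}}\label{s5}

We reduce the theorem to Proposition \ref{flat}. The rectifiability argument is of the kind used in \cite{HT,W2}; we include it for completeness.

\begin{proof}[Proof of Theorem \ref{thm2}]
We use Theorem \ref{reg} with $t_0=T$.

\smallskip
\noindent\textbf{Step 1: The concentration set.}
By \eqref{local} and Helly's theorem, we may assume that $|F_k(t)|^2dV\rightharpoonup\mu_t$ for every $t\in[0,T]$. We may also assume that $|\tau_k|^2dV\,dt\rightharpoonup\omega$ on $M\times[0,T]$. Let $\Phi_\infty(x;r)$ be the limit of the quantities $\Phi(x,T;r)$ of the flows $A_k$. By Theorem \ref{reg}(1),
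\[
\Theta(x)=\lim_{r\to0}\Phi_\infty(x;r)
\]
exists and is finite for every $x$. Put $\Sigma_0=\{\Theta\ge\varepsilon_0\}$.

If $x\notin\Sigma_0$, then $F_k$ is uniformly bounded on some $P_r(x,T)$ by Theorem \ref{reg}(3). So $\Theta=0$ near $x$, and $\Sigma_0$ is closed. By Theorem \ref{reg}(4), a subsequence of $|F_k(T)|$ converges locally uniformly on $M\setminus\Sigma_0$ to a function $f$. On this open set, $\mu_T=f^2dV$.

\smallskip
\noindent\textbf{Step 2: Existence of the density.}
By \eqref{nojump}, $\omega(M\times\{T\})=0$. For any $\eta,s>0$, the Vitali covering lemma shows that
\[
\Hm\Big(\Big\{x:\limsup_{r\to0}r^{-m}\omega(P_r(x,T))>\eta\Big\}\Big)\le\frac C\eta\,\omega(M\times[T-s,T]).
\]
Letting $s\to0$, we obtain
\begin{equation}\label{quiet}
r^{-m}\omega(P_r(x,T))\to0\qquad\text{for $\Hm$-a.e. }x .
\end{equation}
By Theorem \ref{reg}(2), $\mu_T$ vanishes on $\Hm$-null sets.

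Fix $x$ as in \eqref{quiet}, and let $\varphi\in C_c^1(B_R)$, where $B_R\subset T_xM$ and $R\ge1$. Put $\eta_r=r^{-m}\omega(P_{2Rr}(x,T))$. Then \eqref{local}, Theorem \ref{reg}(2) and the Cauchy--Schwarz inequality give
\[
\Big|\int\varphi\,d\mu_T^{x,r}-\int\varphi\,d\mu_{T-r^2}^{x,r}\Big|\le C_\varphi(\eta_r+\eta_r^{1/2})\to0 .
\]
Together with \eqref{tail}, this shows that
\[
r^{-m}\int_Me^{-d(x,\cdot)^2/4r^2}d\mu_T\to\Theta(x).
\]
By Karamata's Tauberian theorem, $r^{-m}\mu_T(B_r(x))\to c_m\Theta(x)$ with $c_m>0$.

It follows that $\Hm(\Sigma_0)<\infty$. In particular, $|F_k(T)|\to f$ almost everywhere, which gives (i). Theorem \ref{preiss} gives (ii).

\smallskip
\noindent\textbf{Step 3: Quantization.}
Fix $x\in\Sigma$ at which \eqref{quiet} holds and $\mu_T^{x,r}\rightharpoonup\theta(x)\Hm|_{T_x\Sigma}$. Choose diagonally $r_i\to0$, $R_i\to\infty$ and $k_i\to\infty$ such that the energy measures of $A_{k_i}(T)$, rescaled by $r_i$, have the same limit, and
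\[
r_i^{-m}\int_{T-r_i^2}^T\int_{B_{R_ir_i}(x)}|\tau_{k_i}|^2\to0 .
\]
There are then times $t_i\in[T-r_i^2,T]$ with
\[
r_i^{2-m}\int_{B_{R_ir_i}(x)}|\tau_{k_i}(t_i)|^2\to0 .
\]
By \eqref{local}, as in Step 2, the rescaled energy measures of $A_{k_i}(t_i)$ also converge to $\theta(x)\Hm|_{T_x\Sigma}$. Proposition \ref{flat}, applied to $A_{k_i}(t_i)$, gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (a), fix $0<T<T_*$ and put $A_k(t)=A(t_k-T+t)$ for large $k$. Condition \eqref{nojump} holds because $E(A(t))$ has a limit as $t\to T_*$.

For (b), pass to a subsequence along which the monotone functions $E(A_k(\cdot))$ converge pointwise. Condition \eqref{nojump} holds at every interior time at which the limit is continuous.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{s6}

Take the constants of Theorem \ref{reg} with $t_0/2$ in place of $t_0$. For $t\ge t_0/2$, define the regularity scale
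\[
\rho(x,t)=\max\{r\le r_0:\ |F|\le r^{-2}\text{ on }P_r(x,t)\}.
\]
It is positive and $1$-Lipschitz in $x$. All constants below depend only on $M,G,\Lambda,t_0$.

\begin{lemma}\label{scale}
{\upshape(1)} For $t\ge t_0/2$ and $0<s\le R$,
\[
\Vol\big(\{\rho(\cdot,t)<s\}\cap B_R(x_0)\big)\le Cs^4R^m .
\]
Consequently $\Vol\{\rho(\cdot,t)<s\}\le Cs^4$ for all $s>0$, and $\|\rho(\cdot,t)^{-2}\|_*\le C$.

{\upshape(2)} If $t\ge t_0$ and $(x',t')\in P_{\rho(x,t)/2}(x,t)$, then
\[
\tfrac12\rho(x,t)\le\rho(x',t')\le C\rho(x,t).
\]
\end{lemma}

\begin{proof}
(1) We may assume $s\le\delta r_0$. Put $r=s/\delta$. If $\rho(x,t)<s$, then $\Phi(x,t;r)>\varepsilon_0$. By \eqref{tail}, there is a fixed $N$ such that
\[
\int_{B_{Nr}(x)}|F(t-r^2)|^2\ge\tfrac12\varepsilon_0r^m .
\]
By Theorem \ref{reg}(2), a maximal disjoint family of such balls centred in $B_R(x_0)$ has at most $C(R/s)^m$ members. Their doubles cover the set in question, which proves the volume bound. Summing it over $s=2^{-j}R$ gives $\int_{B_R(x_0)}\rho^{-3}\le CR^{n-3}$, that is, $\|\rho^{-2}\|_*\le C$.

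(2) Write $\rho=\rho(x,t)$. The lower bound follows from $P_{\rho/2}(x',t')\subset P_\rho(x,t)$. For the upper bound, suppose that $\rho(x',t')=N^2\rho$ with $N\ge2$, and put $r=N\rho\le r_0$. At time $t-r^2$ we have $|F|\le(Nr)^{-2}$ on $B_{Nr/2}(x)$. By \eqref{tail},
\[
\Phi(x,t;r)\le CN^{-4}+Ce^{-N^2/32}.
\]
If the right-hand side is at most $\varepsilon_0$, then Theorem \ref{reg}(3) gives $\rho\ge\delta N\rho$. In either case, $N$ is bounded.
\end{proof}

\begin{proposition}\label{weighted}
At every time $t\ge t_0/2$,
\[
\int_M\rho^{-2}|F|\le C\big(\|F\|_{L^2}+\|\tau\|_{L^2}\big).
\]
\end{proposition}

\begin{proof}
Write $F=\sum_{j\ge0}\psi_j$, where $\psi_0=\Pi_1F$ and $\psi_j=(\Pi_{2^j}-\Pi_{2^{j-1}})F$ for $j\geq1$. Since $\D F=\tau$,
\begin{equation}\label{pieces}
\|\psi_j\|_{L^2}\le2^{1-j}\big(\|F\|_{L^2}+\|\tau\|_{L^2}\big).
\end{equation}
Fix $j$, put $K=2^j$, and let $v$ be given by Theorem \ref{key} for $\psi_j$. Let $\chi=\min\{1,(2-K\rho)_+\}$. Then $|\nabla\chi|\le K$, and by Lemma \ref{scale}(1) the support of $\chi$ has volume at most $CK^{-4}$. Using \eqref{FP}, then \eqref{keyest}, and then the Cauchy--Schwarz inequality, we find
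\begin{align*}
\int_{\{\rho\le1/K\}}\rho^{-2}|\psi_j|&\le\int_M\rho^{-2}(\chi v)^2\le C\|\chi v\|_{W^{1,2}}^2\\
&\le C\int_{\operatorname{supp}\chi}(K^2+|F|)v^2\le C\|\psi_j\|_{L^2}.
\end{align*}
Lemma \ref{scale}(1) also gives $\int_{\{\rho>1/K\}}\rho^{-4}\le C(1+j)$. Therefore
\[
\int_M\rho^{-2}|\psi_j|\le C(1+j)^{1/2}\|\psi_j\|_{L^2}.
\]
Summing over $j$ with \eqref{pieces} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Theorem \ref{reg}(4) and Lemma \ref{scale}(2), for $t\ge t_0$,
\[
|\nabla_A^2F|(x,t)\le C\iint_{P_{\rho(x,t)/2}(x,t)}\rho(x',t')^{-n-4}|F|(x',t')\,dV(x')\,dt' .
\]
Fix $(x',t')$. If it belongs to the cylinder on the right, then $d(x,x')\le\rho(x',t')$ and $0\le t-t'\le\rho(x',t')^2$. The set of such $(x,t)$ has measure at most $C\rho(x',t')^{n+2}$. Fubini's theorem and Proposition \ref{weighted} now give
\[
\int_{t_1}^{t_2}\!\!\int_M|\nabla_A^2F|\le C\int_{t_1-r_0^2}^{t_2}\int_M\rho^{-2}|F|\le C\int_{t_1-r_0^2}^{t_2}\big(\Lambda^{1/2}+\|\tau(t)\|_{L^2}\big)dt .
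\]
The last integral is bounded, because $2\int_0^{T_*}\|\tau\|_{L^2}^2dt\le\Lambda$ and the interval has length at most $2$.
\end{proof}

\end{document}
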